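\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathbb W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\THH}{\mathit{THH}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cof}{\operatorname{cofib}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Duality and the Segal conjecture for $\THH$]{Duality and the Segal conjecture for topological Hochschild homology}
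\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the difference between the fixed points and the homotopy fixed
points of $\THH(B)$, for every connective $S$-algebra $B$ of finite type and
every cyclic $p$-group. After $p$-completion, the cofiber of
$\THH(B)^{C_{p^n}} \to \THH(B)^{hC_{p^n}}$ is the double desuspension of the
Brown--Comenetz dual of $\THH(\cC_B)^{C_{p^{n-1}}}$, where $\cC_B$ is the
category of $B$-modules whose total homotopy is a finite $p$-group. Hence $B$
satisfies the Segal conjecture precisely when $\THH(\cC_B)$ vanishes. A version
with coefficients leads to an algebraic classification: if $B$ is local with
residue field $\F_p$, then the Segal conjecture holds with all coefficients of
finite type if and only if the image of
$\THH_*(B;H\F_p) \to \THH_*(H\F_p) = P(\mu)$ contains no subalgebra
$P(\mu^{p^r})$. This is so, for instance, whenever $B$ maps to $MU$ or $BP$.
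For $BP\langle h\rangle$, $ko$ and $\tmf$ we identify the cofiber of the
Frobenius with a shifted Mahowald--Rezk dual of $\THH(B)$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the error that is made when the fixed points of
topological Hochschild homology are replaced by homotopy fixed points. We
compute this error for all connective $S$-algebras of finite type, with no
commutativity or regularity hypothesis. Let us first recall why the
replacement is made.

Fix a prime $p$, and let $B$ be a connective associative $S$-algebra. Trace
methods \cite{BHM} approach the algebraic $K$-theory of $B$ through the fixed
points of $\THH(B)$ for the subgroups $C_{p^n}$ of the circle group $\T$. What
is accessible to calculation is usually the target of the comparison map
\begin{equation}\label{e1.1}
\gamma_n \colon \THH(B)^{C_{p^n}} \longrightarrow \THH(B)^{hC_{p^n}} .
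\end{equation}
For example, Bruner and Rognes \cite{BR} constructed a spectral sequence for
the continuous homology of such homotopy fixed points, and found its
differentials for $B = MU$, $BP$, $ku$, $ko$ and $\tmf$. To return to
$K$-theory one must know how far $\gamma_n$ is from being an equivalence. The
map $\gamma_1$ has the same cofiber as the Frobenius
\begin{equation}\label{e1.2}
\varphi \colon \THH(B) \longrightarrow \THH(B)^{tC_p} ,
\end{equation}
and we say that $B$ \emph{satisfies the Segal conjecture} if $\varphi$ is a
$p$-adic equivalence. For $B=S$ this is the theorem of Lin \cite{Li} and
Gunawardena \cite{AGM}.

The homological approach of \cite{BR} led Lun{\o}e-Nielsen and Rognes
\cite{LR11} to a proof of the Segal conjecture for $MU$ and $BP$, and
Angelini-Knoll and Quigley \cite{AKQ} treated Ravenel's spectra $X(n)$. For
$H\F_p$, $H\Z$, $\ell$ and $BP\langle h\rangle$ the conjecture fails, but
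$\varphi$ is an equivalence in high degrees, with suitable finite coefficients
\cite{HM}, \cite{BM94}, \cite{AuR}, \cite{HW22}. Such statements pass from
$\gamma_1$ to $\gamma_n$ by \cite{Ts} and \cite{BBLR}. Mathew's survey
\cite{Ma} discusses the case of ordinary rings. All of these results use
special features of $B$. To our knowledge there has been no general
description of the cofiber of $\varphi$, and no necessary and sufficient
condition for it to vanish.

A spectrum has \emph{finite type} if it is bounded below and its mod~$p$
homology is finite in each degree. Let $\cC_B$ be the stable category of left
$B$-modules $Z$ such that $\bigoplus_i \pi_i Z$ is a finite $p$-group. Let $IZ$
denote the Brown--Comenetz dual of a spectrum $Z$, so that
$\pi_i IZ = \Hom(\pi_{-i}Z,\Q/\Z)$. The following is our main result.

\begin{thm}\label{t1.1}
Let $B$ be a connective $S$-algebra of finite type.

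{\rm(a)} For each $n\ge1$ there is a cofiber sequence, after $p$-completion,
\[
\THH(B)^{C_{p^n}} \xrightarrow{\ \gamma_n\ } \THH(B)^{hC_{p^n}}
\longrightarrow \Sigma^{-2} I\bigl(\THH(\cC_B)^{C_{p^{n-1}}}\bigr) .
\]
In particular, the $p$-completed cofiber of $\varphi$ is
$\Sigma^{-2} I\,\THH(\cC_B)$.

{\rm(b)} With $TF(B) = \lim_n \THH(B)^{C_{p^n}}$ there is a cofiber sequence,
after $p$-completion,
\[
TF(B) \longrightarrow \THH(B)^{h\T} \longrightarrow
\Sigma^{-2} I\bigl(\colim_n \THH(\cC_B)^{C_{p^n}}\bigr) ,
\]
where the colimit is formed along the transfer maps.

{\rm(c)} $B$ satisfies the Segal conjecture if and only if
$\THH(\cC_B) \simeq 0$.
\end{thm}

The proof is completed in Section~5. It proceeds through a version with
coefficients, Theorem~\ref{t4.1}, which identifies the cofiber of
\[
\varphi_M \colon \THH(B;M) \longrightarrow \THH(B;M^{\wedge_B p})^{tC_p}
\]
for each $B$-bimodule $M$ of finite type.

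That version has a purely algebraic consequence. Write $H = H\F_p$, and call
$B$ \emph{local} if $\F_p$ is the only simple module over $\pi_0(B)/p$. By
B{\"o}kstedt's theorem $\THH_*(H) = P(\mu)$ is a polynomial algebra over
$\F_p$, with $|\mu|=2$. For local $B$ the map $B \to H$ induces
\[
\rho \colon \THH_*(B;H) \longrightarrow P(\mu) .
\]
This is a map of modules over the divided power algebra $\Gamma$ dual to
$P(\mu)$.

\begin{thm}\label{t1.2}
Let $B$ be a connective local $S$-algebra of finite type.

{\rm(a)} The cofiber of $\varphi_H$ has homotopy groups
$\Sigma^{-2}\Hom_\Gamma(P(\mu), \THH_*(B;H))$.

{\rm(b)} The map $\varphi_M$ is a $p$-adic equivalence for every $B$-bimodule
$M$ of finite type if and only if the image of $\rho$ contains none of the
subalgebras $P(\mu^{p^r})$, for $r\ge0$.
\end{thm}

We prove this in Section~6, in a form that does not require $B$ to be local.

\begin{remark}
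For $B=H$, Theorem~\ref{t1.1}(a) says that the part $\Z/p^n[\sigma^{-1}]\cdot
\sigma^{-1}$ of $\pi_*\THH(H)^{tC_{p^n}}$ in negative degrees is dual to
$\pi_*\THH(H)^{C_{p^{n-1}}} = \Z/p^n[\sigma]$. For $B = H\Z$, the spectrum
$\THH(\cC_B)$ has homotopy $\Q_p/\Z_p$ in degree $-1$ and $\Z_p/j$ in degree
$2j-1$, for $j \ge 1$. The theorem then gives the familiar groups
$\pi_{-2j-1}\THH(\Z)^{tC_p} = \Z_p/j$ for $j\ge0$.
\end{remark}

Section~7 contains applications. The Segal conjecture holds for every local
$B$ of finite type that admits an $S$-algebra map to $MU$ or $BP$, and for
every such $B$ that is a finite bimodule over itself. It also holds for a
commutative $S$-algebra that is acyclic for all Morava $K$-theories. For
$BP\langle h\rangle$, $ko$ and $\tmf$ we identify the cofiber of $\varphi$
with a shift of the Mahowald--Rezk dual of $\THH(B)$, and find the exact
degree above which each $\gamma_n$ is an equivalence.

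The idea of the proof is as follows. In the local case $\cC_B$ is generated
by $H$, and $B$ and $B^! = F_B(H,H)$ act on $H$ by commuting operators. This
gives a map $B \wedge B^! \to F(H,H)$, and one would like to use it to pair
$\THH(B)^{tC_p}$ with $\THH(B^!)$. The obvious target of such a pairing is
zero. However, if $F(H,H)$ is filtered by its Whitehead tower, and the Tate
construction is applied before passing to the colimit, then the class
$\mu^{-1}$ survives. A functional detecting this class makes the pairing
perfect. The only calculation that enters is the one for $B=H$, due to
B{\"o}kstedt and Hesselholt--Madsen.

\section{A filtered comparison map}

We begin by setting up the functors to be used. Smash products, limits and
colimits are always derived, and equivariant spectra are genuine. We identify
a discrete ring or module with its Eilenberg--Mac\,Lane spectrum. The notation
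$Z \le m$ means that $\pi_i Z = 0$ for all $i>m$. This condition is preserved
by extensions, limits and sequential colimits.

A \emph{filtered spectrum} is a sequence $Z_0 \to Z_1 \to \cdots$. We call $d$
the weight of $Z_d$, write $|Z|$ for the colimit and $\gr_d Z$ for the
successive cofibers, and multiply filtered spectra by Day convolution. An
ordinary spectrum $Z$ is regarded as a constant sequence, while $Z(w)$ is zero
in weights less than $w$ and equal to $Z$ from weight $w$ on.

A \emph{pair} $(R,M)$ consists of a filtered $S$-algebra $R$ and a filtered
$R$-bimodule $M$. A map $(R,M) \to (R',M')$ consists of an algebra map
$R \to R'$ and an $R$-bimodule map $M \to M'$. Pairs are multiplied
componentwise. For $m$ a power of $p$, let $U^m(R;M)$ be the $m$-fold cyclic
bar construction, that is, the realization of
\[
[q] \longmapsto (M \wedge R^{\wedge q})^{\wedge m} .
\]
Using the norm of \cite{HHR} we regard it as a filtered $C_m$-spectrum. Its
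underlying filtered spectrum is $\THH(R;M^{\wedge_R m})$. It has the following
properties.
\begin{itemize}
\item[(U1)] $U^m$ is a symmetric monoidal functor of pairs, and
$|U^m(R;M)| \simeq U^m(|R|;|M|)$.
\item[(U2)] There are natural monoidal equivalences of $C_m$-spectra
\[
\Phi^{C_p}\bigl(U^{pm}(R;M)_d\bigr) \simeq U^m(R;M)_{\lfloor d/p\rfloor} .
\]
\item[(U3)] $U^m(R;R)$ is $\THH(R)$ with its usual $C_m$-action, and in this
case (U2) is the cyclotomic structure.
\end{itemize}
Without filtrations these are the standard properties of the norm model; see
\cite{ABGHLM} and \cite{DMPSW} for $M=R$, and \cite{CLMPZ} for general $M$.
The filtered statements follow by keeping track of weights, as in \cite{Br}.
Represent $R$ and $M$ by orthogonal cell spectra in which each cell has a
weight, the $d$-th term being the subcomplex of cells of weight at most $d$.
Then $U^m(R;M)_d$ is the subspectrum of $U^m(|R|;|M|)$ spanned by the products
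of cells of total weight at most $d$. The diagonal isomorphism
$Z^{\wedge m} \cong \Phi^{C_p}(Z^{\wedge pm})$ takes each cell to its $p$-th
power. It therefore multiplies weights by $p$, and restricts to (U2).

Let $G = C_{p^n}$ with $n\ge1$. For a filtered $G$-spectrum $Z$ we put
\[
\Delta(Z) = \colim_d\ \cof\bigl(Z_d \to F(EG_+,Z_d)\bigr) .
\]
Note that the colimit is taken last. If $Z$ is constant, then $\Delta(Z)^G$
is the cofiber of $Z^G \to Z^{hG}$. The maps
$F(EG_+,Z_d) \wedge Y_e \to F(EG_+,(Z\wedge Y)_{d+e})$ induce a natural product
\begin{equation}\label{e2.1}
\Delta(Z) \wedge |Y| \longrightarrow \Delta(Z \wedge Y) .
\end{equation}
Since $\Delta(Z)$ is non-equivariantly trivial, the source is unchanged if
$|Y|$ is replaced by $\widetilde{EG} \wedge |Y|$.

For $G=C_p$ we write
\[
D_d(R;M) = \Delta\bigl(U^p(R;M)_d\bigr)^{C_p}
\qquad\text{and}\qquad
D(R;M) = \colim_d D_d(R;M) .
\]
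By the Tate square and (U2), $D_d(R;M)$ is the cofiber of
\[
\THH(R;M)_{\lfloor d/p\rfloor} \longrightarrow
\bigl(\THH(R;M^{\wedge_R p})_d\bigr)^{tC_p} .
\]
For an ordinary pair $(B,M)$, therefore, $D(B;M)$ is the cofiber of
$\varphi_M$. On fixed points (\ref{e2.1}) gives a natural product
\begin{equation}\label{e2.2}
D(R;M) \wedge \THH(|R'|;|M'|) \longrightarrow D(R\wedge R'; M\wedge M') .
\end{equation}

The arguments in the next lemma are standard; compare \cite[III.1]{NS} and
\cite{KMN}.

\begin{lemma}\label{l2.1}
{\rm(a)} The functor $D_d(R;-)$ is exact. It inverts the maps that are
equivalences in weights at most $d$.

{\rm(b)} Let $R \to R'$ be an algebra map, $M$ an $(R',R)$-bimodule and $L$ an
$(R,R')$-bimodule. The maps of pairs
\[
(R,M) \to (R', M\wedge_R R')
\qquad\text{and}\qquad
(R,L) \to (R', R'\wedge_R L)
\]
induce equivalences on each $U^m$, hence on $\THH$ and on $D_d$.

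{\rm(c)} If $B$ is a connective $S$-algebra and $M$ is a bounded below
bimodule, then $D(B;M) \simeq \lim_j D(B;\tau_{\le j}M)$.
\end{lemma}

\begin{proof}
(a) The functor $\THH(R;-)$ is exact. A cofiber sequence $M' \to M \to M''$
gives a finite equivariant filtration of $\THH(R;M^{\wedge_R p})$. Its first
term is the same construction on $M'$, and its last quotient is that on $M''$.
The other quotients are induced from the trivial group, because $C_p$ acts
freely on the proper non-empty subsets of the $p$ factors. Their Tate
constructions vanish. The second claim holds because weights are non-negative.

(b) The two cases are symmetric. By (U2) it suffices to consider underlying
spectra, for all $m$. Since
$(M\wedge_R R')^{\wedge_{R'} m} \simeq M^{\wedge_R m}\wedge_R R'$, we may take
$m=1$. Both sides of $\THH(R;M) \to \THH(R';M\wedge_R R')$ preserve colimits
in $M$. For the generators $M = (R'\wedge R)(w)$ this map is the identity of
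$R'(w)$.

(c) The connectivity of $M^{\wedge_B m} \to (\tau_{\le j}M)^{\wedge_B m}$
tends to infinity with $j$. Hence $\THH$ and its homotopy orbits commute with
the limit. Homotopy fixed points commute with all limits.
\end{proof}

Our computational input is \cite[Proposition~5.3 and Theorem~5.5]{HM}: the map
\[
\pi_* \THH(H)^{C_{p^{n-1}}} \longrightarrow \pi_* \THH(H)^{tC_{p^n}}
\quad\text{is the inclusion}\quad
\Z/p^n[\sigma_n] \subset \Z/p^n[\sigma_n^{\pm1}] ,
\]
where $|\sigma_n| = 2$. The restriction $F$ to a subgroup and the transfer $V$
satisfy $F(\sigma_{n+1}) = \sigma_n$ and $V(1) = p$. We take $\mu = \sigma_1$.

\begin{lemma}\label{l2.2}
Let $k$ be a full matrix algebra over $\F_p$.

{\rm(a)} $\pi_* D(k;k) \cong P(\mu^{\pm1})/P(\mu)$ as a module over
$\THH_*(H) = P(\mu)$.

{\rm(b)} The spectrum $\Delta(\THH(k))^{C_{p^n}}$ is $\le -2$, and its homotopy
group in degree $-2$ is cyclic of order $p^n$. The transfer from $C_{p^n}$ to
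$C_{p^{n+1}}$ is injective in this degree.
\end{lemma}

\begin{proof}
By the Tate square, $\gamma_n$ has the same cofiber as the map just recalled.
This gives the case $k=H$, since $V(\sigma_n^{-1}) = p\sigma_{n+1}^{-1}$ by
Frobenius reciprocity.

In general, consider the map of pairs $(H,H) \to (k,k)$ that is the unit on
algebras and sends $1$ to a rank one idempotent $e$ on bimodules. On $U^m$ it
induces a $\THH(H)$-linear map. On the geometric fixed points for any subgroup
this is the $\THH(H)$-linear map $\THH(H) \to \THH(k)$ taking $1$ to the class
of $e$, which is an equivalence by Morita invariance.
\end{proof}

\section{Residues}

We now construct the spectrum in which our pairings take their values.

For a spectrum $Z$ let $\tau Z$ be its Whitehead filtration, with
$(\tau Z)_d = \tau_{\ge -d}Z$. The functor $\tau$ is lax symmetric monoidal,
$|\tau Z| \simeq Z$, and $\tau Z$ is constant if $Z$ is connective.

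Let $X$ be a nonzero finite-dimensional $\F_p$-vector space. Put
\[
k = \End_{\F_p}(X), \qquad \cA = F(X,X), \qquad R = \tau\cA,
\qquad W = D(R;R) .
\]
The homotopy of $\cA$ is a matrix algebra over the Steenrod algebra. All that
we shall use is that it is finite in each degree, that $\cA \le 0$, and that
$\pi_0\cA = k$. In particular $R_0 = k$, so there is a map of pairs
$(k,k) \to (R,R)$.

\begin{prop}\label{p3.1}
For each $d\ge0$, the cofiber of $D(k;k) \to D_d(R;R)$ is $\le -2$.
\end{prop}

\begin{proof}
Call a filtered $k$-bimodule $L$ \emph{negative} if each $\gr_w L$ has finite
total homotopy and is $\le 0$. Since $k$ is semisimple, the class of negative
bimodules is closed under $\wedge_k$. Let $\bar R$ be the cofiber of $k \to R$.
It vanishes in weight $0$, and $\gr_w\bar R$ is concentrated in degree $-w$.
Thus $R$, $\bar R$ and $\Sigma\bar R$ are negative.

We claim that
\begin{equation}\label{e3.1}
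D_d(k;L) \le -2 \qquad\text{for every negative $L$.}
\end{equation}
By Lemma~\ref{l2.1}(a) we may assume that $L$ is constant from weight $d$ on.
Every finite discrete $k$-bimodule is a sum of copies of $k$. So $L$ is a
finite extension of bimodules $\Sigma^j k(w)$ with $j\le0$. Now
$D_d(k;\Sigma^j k(w))$ is $\Sigma^j D(k;k)$ if $d \ge pw$, and is zero
otherwise. The claim follows from Lemma~\ref{l2.2}(a).

Let $Q$ be the cofiber of the multiplication $R\wedge_k R \to R$, and let
$Q^q$ be its $q$-fold smash power over $R$. As a map of $(R,k)$-bimodules the
multiplication has the section $r \mapsto r\wedge1$. Hence
$Q \simeq R\wedge_k\Sigma\bar R$, and by induction
\[
Q^q \simeq R \wedge_k (\Sigma\bar R)^{\wedge_k q}
\]
as $(R,k)$-bimodules. So $Q^q$ is negative, and vanishes in weights less than
$q$. There are cofiber sequences of $R$-bimodules
\[
Q^q \wedge_k R \longrightarrow Q^q \longrightarrow Q^{q+1} .
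\]
By Lemma~\ref{l2.1}(b) and (\ref{e3.1}) we have
$D_d(R;Q^q\wedge_k R) \simeq D_d(k;Q^q) \le -2$. Also $D_d(R;Q^q) = 0$ for
$q>d$. Descending induction on $q$ gives $D_d(R;Q) \le -2$.

The map in the statement is the composite
\[
D_d(k;k) \longrightarrow D_d(k;R) \simeq D_d(R;R\wedge_k R)
\longrightarrow D_d(R;R) .
\]
The two arrows have cofibers $D_d(k;\bar R)$ and $D_d(R;Q)$, and both are
$\le -2$.
\end{proof}

Passing to the colimit, we see that
$\F_p\{\mu^{-1}\} = \pi_{-2}D(k;k) \to \pi_{-2}W$ is injective. A map
$\epsilon \colon W \to \Sigma^{-2}IS$ is the same as a homomorphism
$\pi_{-2}W \to \Q/\Z$. We call $\epsilon$ a \emph{residue} if it is nonzero on
the image of $\mu^{-1}$. Residues exist because $\Q/\Z$ is injective.

\section{Duality with coefficients}

From now on $B$ is a connective $S$-algebra of finite type. The ring
$\pi_0(B)/p$ is finite. If it is zero, then $B$ is $p$-adically trivial and
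there is nothing to prove, so we assume that it is not. Let $X$ be the sum of
its simple left modules, and keep the notation $k$, $\cA$, $R$ and $W$ of
Section~3. The action on $X$ gives an algebra map $B \to k$. Put
\[
B^! = F_B(X,X) .
\]
Then $X$ generates $\cC_B$ as a thick subcategory. By Morita invariance
\cite{BlM}, $\THH(\cC_B) \simeq \THH(B^!)$ as cyclotomic spectra. When $B$ is
local, $X = k = H$.

The commuting actions of $B$ and $B^!$ on $X$ define an algebra map
$B \wedge B^! \to \cA$. For a $B$-bimodule $M$ we obtain a $B^!$-bimodule
\[
M^! = F_{B\wedge B^{op}}(M,\cA) \simeq F_B(M\wedge_B X, X) .
\]
For $M=B$ the two meanings of $B^!$ agree. Evaluation is a map of pairs
$(B,M)\wedge(B^!,M^!) \to (\cA,\cA)$. If $M$ is connective, then applying
$\tau$ gives a map of filtered pairs
\begin{equation}\label{e4.1}
(B,M) \wedge (\tau B^!, \tau M^!) \longrightarrow (R,R) .
\end{equation}
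Together with (\ref{e2.2}) this yields a pairing
$D(B;M) \wedge \THH(B^!;M^!) \to W$. Composing with a residue $\epsilon$ and
taking the adjoint, we get
\[
\alpha_M \colon D(B;M) \longrightarrow \Sigma^{-2} I\,\THH(B^!;M^!) .
\]
The pairing is defined for, and natural in, triples consisting of $M$, a
$B^!$-bimodule $L$ and a bimodule map $M\wedge L \to \cA$. Since $M^!$ is the
universal such $L$, the map $\alpha_M$ is natural in $M$. Its source and
target are exact in $M$, so it extends by desuspension to all bounded below
bimodules. The target is $p$-complete, because $\THH(B^!;M^!)$ is a colimit of
$H$-modules.

\begin{thm}\label{t4.1}
For every residue $\epsilon$ and every $B$-bimodule $M$ of finite type,
$\alpha_M$ is a $p$-adic equivalence. Thus there is a cofiber sequence, after
$p$-completion,
\[
\THH(B;M) \xrightarrow{\ \varphi_M\ } \THH(B;M^{\wedge_B p})^{tC_p}
\longrightarrow \Sigma^{-2} I\,\THH(B^!;M^!) .
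\]
\end{thm}

\begin{proof}
\emph{Step 1: it suffices to treat $M=k$.}
By exactness the mod~$p$ reduction of $\alpha_M$ is $\alpha_{M/p}$. We may
therefore assume that the homotopy groups of $M$ are finite $p$-groups. Since
$(\tau_{>j}M)^! \le -j-1$, we have $M^! \simeq \colim_j(\tau_{\le j}M)^!$. So
the target of $\alpha_M$ commutes with the limit of the Postnikov tower of $M$.
The same is true of the source, by Lemma~\ref{l2.1}(c). Using exactness again,
we may assume that $M$ is a simple finite $\pi_0(B)$-bimodule.

Let $\bar B$ be the quotient of $\pi_0(B)/p$ by its radical. Then $M$ is a
module over $\bar B \otimes \bar B^{op}$, which is semisimple because $\F_p$
is perfect. The module $k = X\otimes X^*$ is faithful over this algebra, so it
contains $M$ as a summand.

\emph{Step 2: the theorem holds for the algebra $k$.}
Here we use the same $X$, $W$ and $\epsilon$. In this case the dual of the
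algebra $k$, and of the bimodule $k$, is $F_k(X,X) = H$. The map (\ref{e4.1})
is the scalar multiplication $(k,k)\wedge(H,H) \to (k,k)$, followed by
$(k,k) \to (R,R)$. So the pairing is
\[
D(k;k)\wedge\THH(H) \longrightarrow D(k;k) \longrightarrow W
\xrightarrow{\ \epsilon\ } \Sigma^{-2}IS .
\]
By Lemma~\ref{l2.2}(a), it pairs $\mu^{-1-j}$ with $\mu^j$ to give
$\epsilon(\mu^{-1}) \ne 0$, for each $j\ge0$. It is therefore perfect. By
Step~1 the theorem holds for all $k$-bimodules of finite type.

\emph{Step 3: the case $M=k$ over $B$.}
Let $N = k\wedge_B k$ and $Y = k\wedge_B X$. These have finite type, by the
bar construction. The dual of $N$, formed over $k$, is
\[
F_k(N\wedge_k X, X) = F_k(Y,X) \simeq B^! ,
\]
regarded as an $H$-bimodule through $H = F_k(X,X) \to B^!$. The dual of $k$,
formed over $B$, is $k^! = F_B(Y,X)$. Consider the maps of pairs
\[
(B,k) \longrightarrow (k,N)
\qquad\text{and}\qquad
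(H,F_k(Y,X)) \longrightarrow (B^!,F_B(Y,X)) .
\]
The first is given by $a \mapsto a\wedge1$. The second is the forgetful map,
and is dual to the first. Hence the two resulting maps from
$(B,k)\wedge(H,F_k(Y,X))$ to $(\cA,\cA)$ agree, and we get a commutative square
\[
\xymatrix{
D(B;k) \ar[r]^-{\alpha_k} \ar[d] & \Sigma^{-2}I\,\THH(B^!;k^!) \ar[d] \\
D(k;N) \ar[r]^-{\alpha_N} & \Sigma^{-2}I\,\THH(H;B^!) \rlap{ .}
}
\]
The lower map is a $p$-adic equivalence by Step~2. The left hand map is an
equivalence by Lemma~\ref{l2.1}(b). The same lemma applies to the right hand
map, once we know that composition
\[
F_B(X,X) \wedge_H F_k(Y,X) \longrightarrow F_B(Y,X)
\]
is an equivalence. As a left $k$-module, $Y$ is a sum of suspensions
$\Sigma^{n_i}X$, with only finitely many $n_i$ below any given bound. The
composition map is then the canonical map
$\bigvee_i\Sigma^{-n_i}B^! \to \prod_i\Sigma^{-n_i}B^!$. This is an
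equivalence because $B^! \le 0$.
\end{proof}

The spectrum $D(B;k)$ is already $p$-complete, being the cofiber of a map from
an $H$-module to the Tate construction of a bounded below spectrum. So Step~3
also proves the following.

\begin{cor}\label{c4.2}
$D(B;k) \simeq \Sigma^{-2}I\,\THH(H;B^!)$.
\end{cor}

\section{Cyclic groups}

We now pass from $C_p$ to $G = C_{p^n}$. Let $K = C_{p^j}$ with $1\le j\le n$,
let $K' \subset K$ be the subgroup of index $p$, and let $\cP$ be the family
of proper subgroups of $K$. For a $G$-spectrum $Z$ put
\[
\Psi^K Z = F(\widetilde{E\cP},Z)^K ,
\]
as in \cite{BeR} and \cite{Ni2}. Since $E\cP = E(K/K')$ there is a fiber
sequence
\begin{equation}\label{e5.1}
\Psi^K Z \longrightarrow Z^K \longrightarrow (Z^{K'})^{h(K/K')} .
\end{equation}
Suppose that $Z$ is non-equivariantly trivial. Induction on $j$ in
(\ref{e5.1}) shows two things. If all $\Psi^K Z$ are $p$-adically trivial,
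then so are all $Z^K$. If all $\Psi^K Z$ are $\le m$, then so are all $Z^K$,
and $\Psi^K Z \to Z^K$ is injective on $\pi_m$.

The $K$-spectrum $F(\widetilde{E\cP},Z)$ is trivial on proper subgroups, so
its fixed points and geometric fixed points agree. The map
$F(\widetilde{E\cP},Z)\wedge Y \to F(\widetilde{E\cP},Z\wedge Y)$ therefore
gives a natural product $\Psi^K Z \wedge \Phi^K Y \to \Psi^K(Z\wedge Y)$.

\begin{lemma}\label{l5.1}
Let $Z$ be a $G$-spectrum whose geometric fixed points are all bounded below.
There is a natural equivalence
\[
\Psi^K\Delta(Z) \simeq
\cof\bigl(\Phi^K Z \to (\Phi^{K'}Z)^{t(K/K')}\bigr) ,
\]
compatible with multiplication by $\Phi^K Y$ for other such $G$-spectra $Y$.
\end{lemma}

\begin{proof}
Since $\widetilde{E\cP}$ is non-equivariantly contractible,
$\Psi^K F(EG_+,Z) = 0$ and $\Psi^K\Delta(Z) \simeq \Sigma\Psi^K Z$. By
(\ref{e5.1}) and the Tate square for the $K/K'$-spectrum $Z^{K'}$, this is the
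cofiber of $\Phi^K Z \to (Z^{K'})^{t(K/K')}$.

The fiber of $Z^{K'} \to \Phi^{K'}Z$ has a finite filtration with quotients
$(\Phi^L Z)_{h(K'/L)}$, for $L \subsetneq K'$. The Tate orbit lemma
\cite[Lemma~I.2.1]{NS} says that $(Z'_{hC_p})^{t(C_{p^2}/C_p)} \simeq 0$ for
every bounded below spectrum $Z'$ with $C_{p^2}$-action. It shows that the
$K/K'$-Tate construction vanishes on each of these quotients. This proves the
equivalence. It is induced by the map $Z \to \widetilde{E\cP'}\wedge Z$, where
$\cP'$ is the family of proper subgroups of $K'$, and this map is compatible
with products.
\end{proof}

Let $I_G Y$ be the $G$-spectrum that represents
$Z \mapsto \Hom(\pi_0(Z\wedge Y)^G,\Q/\Z)$. Then $(I_G Y)^K \simeq I(Y^K)$ and
$\Psi^K I_G Y \simeq I\Phi^K Y$. A map $e\colon (Z\wedge Y)^G \to \Sigma^{-2}IS$
determines a $G$-map $Z \to \Sigma^{-2}I_G Y$. Its restriction to $K$ is the
$K$-map determined by the composite of $e$ with the transfer from $K$ to $G$.

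\begin{proof}[Proof of Theorem~\ref{t1.1}]
(a) Let $T = \THH(R)$, a filtered $G$-spectrum, and put $\W = \Delta(T)$. Each
$T_d$ has $(-d)$-connective underlying spectrum. By (U2) and (U3) its geometric
fixed points are also bounded below, and Lemma~\ref{l5.1} gives
\[
\Psi^K\Delta(T_d) \simeq D_{\lfloor d/p^{j-1}\rfloor}(R;R) .
\]
By Proposition~\ref{p3.1}, each $\Psi^K$ of the cofiber of
$\Delta(\THH(k)) \to \Delta(T_d)$ is $\le -2$. Hence the $G$-fixed points of
this cofiber are $\le -2$. Passing to the colimit over $d$ and using
Lemma~\ref{l2.2}(b), we find that
\begin{equation}\label{e5.2}
\Z/p^n \cong \pi_{-2}\Delta(\THH(k))^G \longrightarrow \pi_{-2}\W^G
\end{equation}
is injective. Choose $\epsilon_n \colon \W^G \to \Sigma^{-2}IS$ to be
injective on this subgroup.

For each $K$, the composite
\begin{equation}\label{e5.3}
W \simeq \colim_d \Psi^K\Delta(T_d) \longrightarrow \W^K
\xrightarrow{\ V\ } \W^G \xrightarrow{\ \epsilon_n\ } \Sigma^{-2}IS
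\end{equation}
is a residue. Indeed, the corresponding maps
\[
D(k;k) \simeq \Psi^K\Delta(\THH(k)) \longrightarrow \Delta(\THH(k))^K
\xrightarrow{\ V\ } \Delta(\THH(k))^G
\]
are injective on $\pi_{-2}$, by the remark after (\ref{e5.1}) and
Lemma~\ref{l2.2}(b).

Let $Y = \widetilde{EG}\wedge\THH(B^!)$. The algebra map
$B\wedge\tau B^! \to R$ and the product (\ref{e2.1}) give a $G$-map
$\Delta(\THH(B))\wedge Y \to \W$. Using $\epsilon_n$ we obtain a $G$-map
\[
\alpha \colon \Delta(\THH(B)) \longrightarrow \Sigma^{-2}I_G Y
\]
between non-equivariantly trivial spectra. The map $\Psi^K\alpha$ is adjoint
to the composite of (\ref{e5.3}) with the product
\[
\Psi^K\Delta(\THH(B)) \wedge \colim_d\Phi^K\bigl(\THH(\tau B^!)_d\bigr)
\longrightarrow \colim_d\Psi^K\Delta(T_d) .
\]
By Lemma~\ref{l5.1} and (U2), this product is the pairing
$D(B;B)\wedge\THH(B^!) \to W$ of Section~4. Thus $\Psi^K\alpha$ is the map
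$\alpha_B$ formed with the residue (\ref{e5.3}). It is a $p$-adic equivalence
by Theorem~\ref{t4.1}.

Since this holds for all $K$, the map $\alpha^G$ is a $p$-adic equivalence.
Its source is the cofiber of $\gamma_n$. Its target is $\Sigma^{-2}I(Y^G)$, and
$Y^G \simeq \THH(B^!)^{C_{p^{n-1}}}$ by the cyclotomic structure.

(b) Pass to the colimit of (\ref{e5.2}) along the transfers. This gives an
injection $\Z/p^\infty \to \colim_n\pi_{-2}\W^{C_{p^n}}$. Choose a
homomorphism from the target to $\Q/\Z$ that is injective on this subgroup,
and let the $\epsilon_n$ be its restrictions. Then the maps $\alpha$ for
different $n$ are compatible under restriction to subgroups, which on the
targets is dual to the transfer. Now take the limit over $n$, and use that
$\THH(B)^{h\T} \to \lim_n\THH(B)^{hC_{p^n}}$ is a $p$-adic equivalence.

(c) This follows from (a) for $n=1$, since $IZ \simeq 0$ only if $Z \simeq 0$.
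\end{proof}

\section{The B\"okstedt class}

We next turn Corollary~\ref{c4.2} into algebra. Let $H^e = H\wedge H$. The ring
$P(\mu) = \pi_*(H\wedge_{H^e}H)$ is a Hopf algebra, and $\mu$ is primitive for
degree reasons. Its dual
\[
\Gamma = \pi_* F_{H^e}(H,H)
\]
has a basis of divided powers $x^{[j]}$, in degrees $-2j$, for $j\ge0$. It
acts on $\THH_*(H;H) = P(\mu)$ through the coefficients. This action is dual
to the coproduct, so
\[
x^{[j]}\cdot\mu^m = \binom{m}{j}\mu^{m-j} .
\]

\begin{lemma}\label{l6.1}
The $\Gamma$-module $P(\mu)$ is flat. If $L$ is a bounded above $H$-bimodule
with finite homotopy groups, then evaluation is an isomorphism
\[
P(\mu)\otimes_\Gamma\pi_*F_{H^e}(H,L) \xrightarrow{\ \cong\ } \THH_*(H;L) .
\]
\end{lemma}

\begin{proof}
Let $\Gamma_r$ be the subalgebra spanned by the $x^{[j]}$ with $j<p^r$. For
such $j$ and $i\ge1$ we have $\binom{ip^r-1}{j} \equiv (-1)^j \bmod p$. So
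$P(\mu)$ is free over $\Gamma_r$ on the classes $\mu^{ip^r-1}$. As $\Gamma$ is
the union of the $\Gamma_r$, flatness follows.

Both sides of the evaluation map are thus homological functors of $L$. The map
is an isomorphism for $L=H$, hence for all $L$ with finite total homotopy.
Finally, both sides commute with the colimit $L = \colim_d\tau_{\ge-d}L$,
since $F_{H^e}(H,\tau_{<-d}L) \le -d-1$.
\end{proof}

The map $B\to k$ induces
\[
\rho\colon \THH_*(B;k) \longrightarrow \THH_*(k;k) \cong P(\mu) .
\]
By cyclic invariance $\THH(B;k) \simeq \THH(H;X^*\wedge_B X)$, since
$k = X\wedge_H X^*$. In this way $\THH_*(B;k)$ is a $\Gamma$-module, and
$\rho$ is $\Gamma$-linear. The next result contains Theorem~\ref{t1.2}.

\begin{thm}\label{t6.2}
Let $B$ be a connective $S$-algebra of finite type.

{\rm(a)} $\pi_*D(B;k) \cong \Sigma^{-2}\Hom_\Gamma(P(\mu),\THH_*(B;k))$.

{\rm(b)} The following conditions are equivalent.
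\begin{enumerate}
\item[(i)] $\varphi_M$ is a $p$-adic equivalence for every $B$-bimodule $M$ of
finite type.
\item[(ii)] $\varphi_k$ is an equivalence.
\item[(iii)] The image of $\rho$ contains none of the subalgebras
$P(\mu^{p^r})$, for $r\ge0$.
\end{enumerate}
When they hold, each $\gamma_n$ and the map $TF(B)\to\THH(B)^{h\T}$ are
$p$-adic equivalences.
\end{thm}

\begin{proof}
(a) By adjunction $B^! \simeq I(X^*\wedge_B X)$ as $H$-bimodules, so that
$F_{H^e}(H,B^!) \simeq I\,\THH(B;k)$. Let $\Lambda = \pi_*F_{H^e}(H,B^!)$. It
is the linear dual of $\THH_*(B;k)$, which is finite in each degree. By
Corollary~\ref{c4.2} and Lemma~\ref{l6.1},
\[
\pi_*D(B;k) \cong \Sigma^{-2}\Hom(P(\mu)\otimes_\Gamma\Lambda,\F_p)
\cong \Sigma^{-2}\Hom_\Gamma(P(\mu),\THH_*(B;k)) .
\]

(b) Conditions (i) and (ii) are equivalent by the reduction in Step~1 of the
proof of Theorem~\ref{t4.1}. Condition (ii) says that
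$P(\mu)\otimes_\Gamma\Lambda = 0$.

Since $B^!$ is an algebra in $H$-bimodules, $\Lambda$ is a ring, and $\Gamma$
acts on it through the ring homomorphism $\eta\colon\Gamma\to\Lambda$ induced
by $H\to B^!$. Let $J$ be the kernel of $\eta$. If $JP(\mu) = P(\mu)$, then
$P(\mu)\otimes_\Gamma\Lambda = 0$ because $J\Lambda = 0$. Conversely, by
flatness $P(\mu)/JP(\mu)$ injects into $P(\mu)\otimes_\Gamma\Lambda$. So (ii)
is equivalent to $JP(\mu) = P(\mu)$.

The identification of $\Lambda$ in (a) is natural for the map $B\to k$. Hence
$\eta$ is dual to $\rho$, and $J$ is spanned by those $x^{[j]}$ for which
$\mu^j$ is not in the image of $\rho$. Therefore $\mu^m$ lies in $JP(\mu)$ if
and only if there is such a $j$ with $\binom{m+j}{j}\not\equiv0 \bmod p$. The
last condition means that there is no carry when $m$ and $j$ are added in base
$p$.

Suppose that (iii) holds, and let $m<p^r$. There is a multiple $j$ of $p^r$
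with $\mu^j$ not in the image, and adding $m$ to $j$ produces no carry. Hence
$JP(\mu) = P(\mu)$. Suppose instead that the image contains $P(\mu^{p^r})$.
Then no $j$ with $x^{[j]}\in J$ is divisible by $p^r$, so adding $m = p^r-1$ to
any such $j$ produces a carry. Hence $\mu^{p^r-1}\notin JP(\mu)$.

Finally, (i) for $M=B$ gives $\THH(\cC_B)\simeq0$. All geometric fixed points
of this cyclotomic spectrum then vanish, and so do its $C_{p^n}$-fixed points.
The last claim follows from Theorem~\ref{t1.1}.
\end{proof}

\section{Examples}

In this section all $S$-algebras are connective, local and of finite type. We
say that $B$ satisfies the Segal conjecture \emph{with coefficients} if the
conditions of Theorem~\ref{t6.2}(b) hold.

\begin{cor}\label{c7.1}
The Segal conjecture with coefficients holds for $B$ in each of the following
cases.

{\rm(a)} There is an $S$-algebra map $B\to B'$, and it holds for $B'$.

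{\rm(b)} There is an $S$-algebra map from $B$ to $MU_{(p)}$ or to $BP$.

{\rm(c)} $B$ is a finite module over $B\wedge B^{op}$.
\end{cor}

\begin{proof}
(a) The map $\rho$ for $B$ factors through that for $B'$.

(b) The rings $\THH_*(MU;H)$ and $\THH_*(BP;H)$ are exterior algebras on
generators of odd degree; compare \cite[\S6]{BR}. Here $BP$ has its $E_4$
structure \cite{BaM}, so in both cases $\rho$ is a ring homomorphism. It
therefore vanishes in positive degrees. Now use (a).

(c) In this case $\THH_*(B;H)$ is finite.
\end{proof}

Part (b) includes the cases $MU$, $BP$ and $X(n)$ of \cite{LR11} and
\cite{AKQ}. It also covers $MSU$, $MSp$, and the Thom spectrum of any loop map
$\Omega Y\to BU$ with $Y$ simply connected of finite type. Part (c) applies to
Mahowald's spectra $y(n)$. These are Thom spectra of loop maps out of
$\Omega Y$ for a finite complex $Y$, and so are built as bimodules from one
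free cell for each cell of $Y$.

With some commutativity the criterion simplifies.

\begin{cor}\label{c7.2}
If $B$ is an $E_2$ ring spectrum, then it satisfies the Segal conjecture with
coefficients if and only if $\rho$ vanishes in positive degrees.
\end{cor}

\begin{proof}
The map $B\to H$ is an $E_2$ map, so $\rho$ is a ring homomorphism. Suppose
that its image contains $\mu^m$ with $m>0$, and that the coefficient of $p^r$
in the $p$-adic expansion of $m$ is nonzero. Applying $x^{[m-p^r]}$ shows that
the image contains $\mu^{p^r}$, and hence $P(\mu^{p^r})$. The converse is clear.
\end{proof}

The failure of the conjecture for $H\F_p$, $H\Z$ and $\ell$ is related in
\cite{LR11} to their chromatic truncation. The next example shows that finite
chromatic height is not by itself an obstruction.

\begin{prop}
Let $B$ be the commutative $S$-algebra obtained from $S$ by freely setting
$p^2=0$. Then $K(n)_*B = 0$ for all $0\le n<\infty$, and $B$ satisfies the
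Segal conjecture with coefficients.
\end{prop}

\begin{proof}
The first claim holds for every rationally trivial commutative $S$-algebra, by
\cite[Theorem~2.1]{MNN}.

Let $A = \Sym(S^0)$ be the free commutative $S$-algebra on a class $a$ of
degree $0$. For $i = 1,2$ let $B_i = S\wedge_A S$, formed along
$a\mapsto p^i$ and $a\mapsto0$. Thus $B = B_2$. Each $B_i$ is local, and it
has finite type since $H\wedge B_i\simeq\Sym_H(\Sigma H)$.

We have $\THH(A;H)\simeq\Sym_H(\Sigma H)$, and $\THH(-;H)$ preserves pushouts
of commutative $S$-algebras over $H$. So
$\THH(B_i;H)\simeq\Sym_H(\Sigma^2H)$. The self-map $a\mapsto pa$ of $A$
induces a map $B_2\to B_1$, which multiplies the generator in degree $2$ by
$p$. The map $\THH(B_2;H)\to\THH(H)$ of commutative $H$-algebras factors
through $\THH(B_1;H)$, so it sends the free generator to zero. Hence it
factors through $H$, and $\rho$ vanishes in positive degrees.
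\end{proof}

We turn to the algebras for which the conjecture holds only in high degrees.
Let $C_h^f Z$ be the fiber of the finite localization $Z\to L_h^f Z$, with
$C_{-1}^f Z = Z$. The functor $IC_h^f$ is the duality studied by Mahowald and
Rezk \cite{MR}.

\begin{thm}\label{t7.4}
Suppose that $B$ is $p$-complete and that $\pi_*(H\wedge_B H)$ is finite, with
top degree $d$. Let $V$ be a finite complex of type $h+1$ at $p$ such that
$\pi_*(V\wedge B)$ is finite, with top degree $e$.

{\rm(a)} For each $n\ge1$, the highest nonzero homotopy group of the cofiber
of $V\wedge\gamma_n$ lies in degree $d+e-2$.

{\rm(b)} There is a cofiber sequence, after $p$-completion,
\[
\THH(B) \xrightarrow{\ \varphi\ } \THH(B)^{tC_p}
\longrightarrow \Sigma^{-2}IC_h^f\,\THH(B) .
\]
\end{thm}

\begin{proof}
(a) The lowest homotopy group of $B^! = I(H\wedge_B H)$ lies in degree $-d$,
and is also the lowest homotopy group of $\THH(H;B^!)$. By
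Corollary~\ref{c4.2}, the top degree of $D(B;H)$ is $d-2$. There is a bimodule
map $\Sigma^eH\to V\wedge B$ whose cofiber is a finite extension of bimodules
$\Sigma^iH$ with $i\le e$. So $V\wedge D(B;B)\simeq D(B;V\wedge B)$ has top
degree $d+e-2$. By Lemma~\ref{l5.1} this spectrum is
$\Psi^K(V\wedge\Delta(\THH(B)))$ for every $K$. The remark after (\ref{e5.1})
finishes the proof.

(b) The minimal cell structure of $H$ as a $B$-module is finite, since its
cells correspond to a basis of $\pi_*(H\wedge_B H)$. Thus $H$ is a compact
$L_h^f$-acyclic $B$-module. The compact $L_h^f$-acyclic modules form the thick
subcategory generated by $V\wedge B$, and $V\wedge B$ lies in $\cC_B$. So this
thick subcategory equals $\cC_B$. The localization theorem \cite{BlM} gives a
fiber sequence
\[
\THH(\cC_B)\longrightarrow\THH(B)\longrightarrow
\THH(L_h^fB)\simeq L_h^f\THH(B) .
\]
Now apply Theorem~\ref{t1.1}(a).
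\end{proof}

The theorem applies to the $p$-completion of $BP\langle h\rangle$, where
$d = \sum_{i=0}^h(2p^i-1)$. At $p=2$ it applies to $ko$, with $h=1$ and $d=6$,
and to $\tmf$, with $h=2$ and $d=23$. In these cases $\pi_*(H\wedge_B H)$ is
dual to the subalgebra $E(Q_0,\dots,Q_h)$, $A(1)$ or $A(2)$ of the Steenrod
algebra, respectively. For $BP\langle h\rangle$ the existence of some bound
as in (a) is due to Hahn and Wilson \cite{HW22}.

\section{Generalizations and comments}

We close by relating these results to earlier work and noting their limits.

First, for $B=S$ the map $\rho$ is the unit of $P(\mu)$. Theorem~\ref{t1.2}
then says that $M\to(M^{\wedge p})^{tC_p}$ is a $p$-adic equivalence for every
spectrum $M$ of finite type. This is the theorem of Lin and Gunawardena, in
the form given in \cite{LR12}, and we have not used it. The idea that it can
be deduced from B{\"o}kstedt periodicity is due to Hahn and Wilson \cite{HW21}
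for $p=2$. It was developed by Angelini-Knoll and Zou \cite{AKZ} and by
Nikolaus \cite{Ni1}, whose computational input is the same as ours. Those
proofs use descent spectral sequences and concern the sphere.

Second, Theorem~\ref{t1.1}(c) for $B=S$ gives $\THH(F(H,H))\simeq0$. This
explains why the order of the Tate construction and the colimit matters in the
definition of $W$: in the other order one gets zero. Decompleted Tate
constructions of a related kind occur in Kaledin's co-periodic cyclic homology
\cite{Ka}.

Third, other dualities for $\THH$ are known under stronger hypotheses.
Greenlees \cite{Gr} proved that $\THH(B;H)$ is Gorenstein when $B$ is
commutative and $H$ is a finite $B$-module. Campbell \cite{Ca} compared $\THH$
of an augmented algebra with that of its Koszul dual, under finiteness
assumptions. In Theorem~\ref{t1.1} the algebra need not be augmented over $S$,
and $\THH(B^!)$ is dual to the cofiber of the Frobenius. It is in general not
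dual to $\THH(B)$, as the case $B=S$ shows.

Finally, Theorem~\ref{t6.2} concerns all coefficients at once. For the single
bimodule $M=B$ the exact criterion is Theorem~\ref{t1.1}(c), and we do not
claim that the two conditions agree. The equivalences in Theorem~\ref{t1.1}
depend on a choice of residues. They are equivariant for each finite cyclic
$p$-group, but we have not determined the action of the full circle group on
$W$. The finite type hypothesis is needed for the duality as stated, since an
infinite-dimensional vector space differs from its double dual.

\end{document}
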